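\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title{Entire curves on log Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth, projective, rationally connected variety and $D$ a simple normal crossing divisor such that $-(K_X+D)$ is nef. We prove that Runge's approximation theorem, with interpolation, holds for maps from $\CC$ to $X\setminus D$. Hence $X\setminus D$ contains a dense entire curve and its Kobayashi pseudodistance vanishes. This confirms the conjectures of Kobayashi and Campana for simple normal crossing log Calabi--Yau pairs with affine interior or with maximal boundary, for instance for the complement of a smooth hypersurface of degree $n+1$ in $\PP^n$. The main technical step shows that every rational fibration of $X$ is crossed by a family of $\CC^*$-curves, provided that these are allowed to lie at infinity.
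\end{abstract}

\maketitle

By a {\it pair} $(X,D)$ we mean a smooth, complex, projective variety $X$ together with a reduced, simple normal crossing divisor $D$. Its {\it interior} is $U:=X\setminus D$, and an {\it entire curve} is a holomorphic map $\CC\to U$. One expects entire curves to be scarce if $K_X+D$ is positive and plentiful if $K_X+D$ is trivial or negative.

The borderline is formed by the {\it log Calabi--Yau} pairs, those with $K_X+D\sim_{\QQ}0$. Their interiors are special in the sense of Campana. Thus the conjectures of \cite{Cam04, Cam11}, which extend a question of Kobayashi on compact Calabi--Yau manifolds \cite{Kob76}, predict that $U$ contains a Zariski dense entire curve and that its Kobayashi pseudodistance is identically zero. We prove both for rationally connected $X$, in the following stronger form.

\begin{defn}
A map is called {\it holomorphic on a compact set} if it is given, and holomorphic, on a neighborhood of that set. For a nonzero polynomial $p(z)$ we write $f\equiv g \bmod p$ if $f$ and $g$ have the same $(k-1)$-jet at every $k$-fold zero of $p$.

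Fix a complete Riemannian metric on $U$. We say that $U$ has the {\it Runge property} if the following holds. Let $L\subset\CC$ be a compact set with connected complement, $f:L\to U$ a holomorphic map, $p$ a polynomial whose zeros lie in $L$ and $\epsilon>0$. Then there is an entire curve $g:\CC\to U$ such that $\dist(f,g)<\epsilon$ on $L$ and $g\equiv f\bmod p$.
\end{defn}

\begin{thm}\label{main.thm}
Let $(X,D)$ be a pair such that $X$ is rationally connected and $-(K_X+D)$ is nef. Set $U:=X\setminus D$.
\begin{enumerate}
\item $U$ has the Runge property.
\item There is an entire curve in $U$ with arbitrarily prescribed finite jets at the points of any closed, discrete subset of $\CC$.
\item Every countable subset of $U$ lies on an entire curve. In particular, there is an entire curve that is dense in the Euclidean topology.
\item The Kobayashi pseudodistance and the Kobayashi--Royden pseudometric of $U$ vanish identically.
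\end{enumerate}
\end{thm}

For the most studied log Calabi--Yau pairs, rational connectedness comes for free.

\begin{cor}\label{main.cor}
The conclusions of Theorem \ref{main.thm} hold if $(X,D)$ is a pair and
\begin{enumerate}
\item either $U$ is affine and $-(K_X+D)$ is nef,
\item or $K_X+D\sim_{\QQ}0$ and $D$ has a $0$-dimensional stratum.
\end{enumerate}
In particular, they hold for the complement of every simple normal crossing hypersurface of degree $\leq n+1$ in $\PP^n$.
\end{cor}

Much is known for surfaces. For example, Buzzard and Lu \cite{BL00} show that the complement of a smooth plane cubic is holomorphically dominated by $\CC^2$. For $D=0$, dense entire curves were constructed by Campana and Winkelmann \cite{CW23}. Runge approximation for compact targets is studied in \cite{Gou12, AF}, and our Runge property is the planar case of the Oka-1 property introduced in \cite{AF}.

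If $K_X+D$ is negative, one can look for algebraic maps $\Aff^1\to U$; see \cite{KM99, CZ19, CT26} for rational curves with prescribed contact along $D$. This is not possible in the log Calabi--Yau case, since there a very general point of $U$ does not lie on any $\Aff^1$-curve. To our knowledge, the existence of a Zariski dense entire curve was open already for the complement of a general quartic surface in $\PP^3$.

\begin{say}[Outline of the proof]
The Runge property follows once any two holomorphic maps, defined on adjacent rectangles, can be glued approximately. We prove this first for maps that have the same projection under a rational fibration $q:X\map B$, and then decrease the dimension of $B$ step by step.

Each step needs a family of $\CC^*$-curves that are not contracted by $q$. These need not cover $U$. They may lie inside $D$, or even be infinitely near to a point; all that matters is that large compact pieces of them can be pushed into $U$. With this much freedom they can be found by bend-and-break on the strata of a suitable crepant model of $(X,D)$.

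The analytic part belongs to the circle of ideas around Gromov's sprays \cite{Gro89, For17, AF}. The use of horizontal rational curves of minimal degree goes back to \cite{KMM92}, and bend-and-break relative to a boundary to \cite{KM99}.
\end{say}

Both assumptions of Theorem \ref{main.thm} are discussed in Section \ref{sec.examples}. We use the smoothness of the strata of $D$ in an essential way, so the following is left open.

\begin{ques}
Let $(X,D)$ be a projective, dlt, log Calabi--Yau pair with $D$ reduced and $X$ rationally connected. Does a resolution of $X\setminus D$ have the Runge property?
\end{ques}

\section{Broken maps}

In this section $(X,D)$ is any pair. A {\it rectangle} is a compact set $[a,b]\times I\subset {\mathbb R}^2=\CC$, where $I$ is an interval. We write $\BB^n\subset\CC^n$ for a closed ball around $0$, whose radius may be decreased when needed.

\begin{say}[Local sprays]\label{spray.say}
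Let $R$ be a rectangle, $N$ a complex manifold of dimension $n$ and $f:R\to N$ a holomorphic map. Then there is a holomorphic map
$$
F:R\times\BB^n\to N
$$
such that $F(z,0)=f(z)$ and $\partial_wF(z,0)$ is invertible for every $z$. We call $F$ a {\it local spray} around $f$.

This is standard; see \cite{For17}. By \cite{Siu76}, every Stein submanifold has a Stein neighborhood. Apply this to the graph of $f$ in $\CC\times N$, extend a frame of $f^*T_N$ to vertical vector fields and compose their flows.
\end{say}

\begin{defn}\label{broken.defn}
A {\it broken map} $f$ on a rectangle $R=[a,b]\times I$ consists of a subdivision $a=x_0<\cdots<x_m=b$ and of holomorphic maps
$$
f_j:[x_{j-1},x_j]\times I\to U,
$$
called its {\it pieces.} The segments $\gamma_j=\{x_j\}\times I$, for $0<j<m$, are its {\it cuts.} Note that $f_j$ and $f_{j+1}$ are both defined near $\gamma_j$.

We say that $f$ is {\it approximable} if, for every $\eta>0$ and every polynomial $p$ whose zeros lie in $R$ and off the cuts, there is a holomorphic map $g:R\to U$ such that $g\equiv f\bmod p$, and $\dist(f,g)<\eta$ at all points of distance $\geq\eta$ from the cuts.
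\end{defn}

\begin{say}[Small changes]\label{change.say}
Given $f$, $\eta$ and $p$, we may replace $f$ by a broken map $f'$, and $\eta$ by $\eta/2$, provided that
\begin{enumerate}
\item the cuts of $f'$ avoid the zeros of $p$ and lie within $\eta/2$ of the cuts of $f$,
\item $\dist(f,f')<\eta/2$ at all points of distance $\geq\eta$ from the cuts of $f$, and
\item $f'\equiv f\bmod p$.
\end{enumerate}
For instance, we may move a cut slightly or insert thin new pieces next to it.
\end{say}

\begin{defn}\label{gluing.defn}
Let $q:X\map B$ be a dominant rational map to a projective variety. We say that $q$ has the {\it gluing property} if there is a dense, Zariski open subset $U^0\subset U$, on which $q$ is a morphism, such that every broken map satisfying the following conditions is approximable.
\begin{enumerate}
\item $f_j(\gamma_j)$ and $f_{j+1}(\gamma_j)$ are contained in $U^0$ for every cut $\gamma_j$.
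\item $q\circ f_j=q\circ f_{j+1}$ near $\gamma_j$ for every cut $\gamma_j$.
\end{enumerate}
We are free to shrink $U^0$. The identity map of $X$ has the gluing property, since then the pieces already fit together.
\end{defn}

Next we say what we mean by a family of $\CC^*$-curves that may lie at infinity.

\begin{defn}\label{cyl.defn}
A {\it cylinder} for $q:X\map B$ consists of a smooth, irreducible variety $Y$, a smooth morphism $s:Y\to\Aff^1$ with fibers $Y_s$, and a dominant morphism $\pi:Y\to X$, such that
\begin{enumerate}
\item $Y_0\cong M\times\CC^*$ for a smooth, irreducible, affine variety $M$,
\item $\pi^{-1}(D)\subset Y_0$, and
\item the map $\psi:=(q\circ\pi)|_{Y_0}:M\times\CC^*\map B$ is not constant on a general $\{m\}\times\CC^*$.
\end{enumerate}
Here $\psi$ makes sense since the rational map $q\circ\pi$ is defined at the generic point of the divisor $Y_0$. The cylinder is called {\it dominant} if $\psi$ is dominant.
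\end{defn}

Theorem \ref{main.thm} rests on the next two results. The first is analytic and the second is algebraic.

\begin{thm}\label{glue.thm}
Assume that $q:X\map B$ has the gluing property and a dominant cylinder. Then there is a dominant map $r:B\map B'$ such that $\dim B'<\dim B$ and $r\circ q$ has the gluing property.
\end{thm}

\begin{thm}\label{cyl.thm}
Assume that $X$ is rationally connected and $-(K_X+D)$ is nef. Then every dominant map $q:X\map B$ with $\dim B>0$ has a dominant cylinder.
\end{thm}

\section{Reduction steps}

We deduce the results of the introduction from Theorems \ref{glue.thm} and \ref{cyl.thm}.

\begin{say}[Proof of Theorem \ref{main.thm}]
Starting with the identity and applying Theorems \ref{cyl.thm} and \ref{glue.thm} repeatedly, we see that the constant map has the gluing property, with some open set $U^0$.

{\it Step 1. Every broken map is approximable.} Let $F_j$ be a local spray around the piece $f_j$. Replace $f_j(z)$ by $F_j(z,p(z)w)$ for a small, general $w$. Then the image of $f_j$ meets $U^0$, so only isolated points are mapped to $U\setminus U^0$. After moving the cuts slightly, (\ref{gluing.defn}.1) holds, while (\ref{gluing.defn}.2) is vacuous.

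{\it Step 2. A holomorphic map on a rectangle can be approximated, modulo $p$, by entire curves.} The map is defined on a slightly wider rectangle. Attach constant pieces to this on both sides. Step 1 gives an approximation on an arbitrarily wide rectangle. After rotating the coordinate by a right angle, the same argument increases the height. We repeat this along an exhaustion of $\CC$ by rectangles, with summable errors. The limit exists and maps to $U$ since the metric is complete.

{\it Step 3. The Runge property.} Let $f:L\to U$ be given. Since $\CC\setminus L$ is connected, $L$ is covered by finitely many disjoint, bounded, simply connected domains $\Omega_j$ on which $f$ is holomorphic. Let $\phi$ map each $\Omega_j$ conformally onto $(2j,2j+1)\times(0,1)$. Inside these squares choose rectangles $R_j=[a_j,b_j]\times I$ whose interiors cover $\phi(L)$. The maps $f\circ\phi^{-1}$ on the $R_j$, with constant pieces between them, form a broken map. By Steps 1 and 2 there is an entire curve $g$ that is close to $f\circ\phi^{-1}$ on $\phi(L)$ and has the required jets. By Runge's theorem there is a polynomial $P\equiv\phi\bmod p$ that is as close to $\phi$ on $L$ as we wish. Then $g\circ P$ proves (1).

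{\it Step 4. Interpolation.} Exhaust $\CC$ by closed discs $\Delta_\nu$ whose boundaries avoid the given discrete set. Suppose that the entire curve $g_\nu$ has the prescribed jets in $\Delta_\nu$. Let $L$ be the union of $\Delta_\nu$ and the finitely many given points of $\Delta_{\nu+1}\setminus\Delta_\nu$. By (1) there is an entire curve $g_{\nu+1}$ that has the prescribed jets in $\Delta_{\nu+1}$ and is $2^{-\nu}$-close to $g_\nu$ on $\Delta_\nu$. The limit proves (2), and (3) is a special case. By (2), any two points lie on an entire curve and every tangent vector is tangent to one. This gives (4).\qed
\end{say}

\begin{say}[Proof of Corollary \ref{main.cor}]
We need to check that $X$ is rationally connected. By \cite[Sec.~2]{KX16}, every log canonical center of a log Calabi--Yau pair dominates the base of the maximal rationally connected fibration. In case (2) some center is a point, so this base is a point.

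In case (1), $U$ has a projective compactification whose boundary is the support of an effective, ample divisor. Blowing it up outside $U$, we get a pair $(X',D')$ with interior $U$, a birational morphism $g:X'\to X$ and an effective, ample divisor $A$ with support $D'$. Write $K_{X'}+\Delta'=g^*(K_X+D)$. Then $\Delta'$ is supported on $D'$ and has coefficients $\leq1$. For a small rational $\epsilon>0$, choose a general effective $\QQ$-divisor $A'$, with small coefficients, in the ample class $\epsilon A-g^*(K_X+D)$. Then
$$
\Theta:=\Delta'-\epsilon A+A'
$$
has simple normal crossing support and coefficients $<1$, and $K_{X'}+\Theta\sim_{\QQ}0$. Thus $(X,g_*\Theta)$ is klt, $g_*\Theta$ is effective and big, and $K_X+g_*\Theta\sim_{\QQ}0$. So $X$ is of Fano type, hence rationally connected by \cite{Zha06}.\qed
\end{say}

\section{Matching sprays}

The following nonlinear Cousin problem is a variant of the gluing lemmas of Oka theory; compare \cite[Chap.~5]{For17}. For a rectangle $P$, let $A(P)$ be the Banach space of continuous functions on $P$ that are holomorphic in its interior.

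\begin{lem}\label{match.lem}
Let $P_i=[a_i,b_i]\times I$, for $1\leq i\leq m$, be rectangles ordered from left to right. Assume that the overlaps $O_i:=P_i\cap P_{i+1}$ are pairwise disjoint and have nonempty interiors. Let $p$ be a polynomial without zeros on the $O_i$, let $N$ be a complex manifold and let
$$
H_i^-:O_i\times\BB^{n_i}\to N,\qquad H_i^+:O_i\times\BB^{n_{i+1}}\to N
$$
be holomorphic maps such that $H_i^-(z,0)=H_i^+(z,0)$ and the $\partial_wH_i^\pm(z,0)$ are surjective. Let $H^\pm_{i,\nu}$ be holomorphic maps on the same sets that converge uniformly to $H_i^\pm$.

Then, for $\nu\gg1$, there are $u_{i,\nu}\in p\cdot A(P_i)^{n_i}$ that converge uniformly to $0$ and satisfy
$$
H^-_{i,\nu}\bigl(z,u_{i,\nu}(z)\bigr)=H^+_{i,\nu}\bigl(z,u_{i+1,\nu}(z)\bigr)\quad\mbox{for } z\in O_i.
$$
\end{lem}

Proof. Set $d=\dim N$. The inverse of a local spray around $H_i^\pm(z,0)$ gives coordinates on $N$ that depend holomorphically on $z\in O_i$. After shrinking the balls, we may thus assume that all maps have values in $\CC^d$ and $H_i^\pm(z,0)=0$.

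Set $E:=\bigoplus_iA(O_i)^d$, with the maximum norm. We claim that there is a bounded linear operator
$$
S:E\to\textstyle\bigoplus_i\, p\cdot A(P_i)^d\quad\mbox{such that}\quad (Sc)_i-(Sc)_{i+1}=c_i \mbox{ on } O_i.
$$
Assume first that $p=1$. Let $\chi_i$ be a smooth function of $\operatorname{Re}z$ that equals $0$ near the left side of $O_i$ and $1$ near its right side. Define $v_i$ on $P_i$ to be $\chi_ic_i$ on $O_i$, $(\chi_{i-1}-1)c_{i-1}$ on $O_{i-1}$ and $0$ elsewhere. Then $v_i-v_{i+1}=c_i$, so the $\partial v_i/\partial\bar z$ patch to a bounded function on $\bigcup P_i$. Its Cauchy transform $v$ is continuous and is bounded by a constant times $\|c\|$. Set $(Sc)_i:=v_i-v$. For arbitrary $p$, use $c\mapsto p\,S(c/p)$.

The matrices $A_i^\pm(z):=\partial_wH_i^\pm(z,0)$ have holomorphic right inverses on $O_i$. Apply Runge's theorem on $O_{i-1}\cup O_i$. We get $n_i\times d$ matrices $T_i$ with polynomial entries such that
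$$
\|A_i^-T_i-1\|\leq\frac1{8\|S\|}\quad\mbox{and}\quad\|A_i^+T_{i+1}-1\|\leq\frac1{8\|S\|}\quad\mbox{on } O_i.
$$
Define maps $\Phi_\nu$ from a small ball in $E$ to $E$ by
$$
\Phi_\nu(c)_i:=H^-_{i,\nu}\bigl(z,T_i(Sc)_i\bigr)-H^+_{i,\nu}\bigl(z,T_{i+1}(Sc)_{i+1}\bigr),
$$
and define $\Phi$ similarly, using the $H_i^\pm$. Then $\Phi(0)=0$ and $\|d\Phi(0)-1\|\leq\frac14$. By the Cauchy estimates, $\|d\Phi_\nu-1\|\leq\frac12$ holds on a fixed smaller ball for $\nu\gg1$, and $\Phi_\nu(0)\to0$. The contraction $c\mapsto c-\Phi_\nu(c)$ therefore has a fixed point $c_\nu$ with $\|c_\nu\|\leq2\|\Phi_\nu(0)\|$. Take $u_{i,\nu}:=T_i(Sc_\nu)_i$.\qed

\medskip

Note that the maps $H^\pm_{i,\nu}$ are given only on the overlaps. In our application there is no control over what happens between the overlaps.

\section{Gluing along cylinders}

We start with the quotient of $B$ by a family of open curves. This is a version of the construction in \cite[Sec.~IV.4]{Kol96}.

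\begin{lem}\label{quot.lem}
Let $B$ be a projective variety, $M$ a smooth variety, $V\subset M\times\CC^*$ a dense open subset and $\psi:V\to B$ a smooth morphism that is not constant on the general fiber of $V\to M$. Call $(y,y')\in V\times_MV$ a {\rm link} from $\psi(y)$ to $\psi(y')$.

Then there is a dense open subset $B^1\subset\psi(V)$ and a dominant morphism $r:B^1\to B'$ to a projective variety such that $\dim B'<\dim B$, and any two points in a fiber of $r$ are joined by a chain of links.
\end{lem}

Proof. Being joined by a chain is an equivalence relation on the open set $B^0:=\psi(V)$. For $b\in B^0$, let $E_N(b)$ be the constructible set of endpoints of chains of $N$ links starting at $b$. Among the irreducible components of the closures in $B^0$ of all the $E_N(b)$, choose one of maximal dimension and call it $F_b$.

Let $\Lambda$ be an irreducible component of the variety of links starting in $F_b$. It is open in $\Lambda_0\times\CC^*$ for some irreducible component $\Lambda_0$ of $\psi^{-1}(F_b)$, and $\Lambda_0$ dominates $F_b$ since $\psi$ is smooth. Moreover, $\Lambda$ contains the links $(y,y)$ for $y\in\Lambda_0$. So the closure of the set of endpoints of $\Lambda$ is irreducible, contains $F_b$ and lies in the closure of some $E_N(b)$. By maximality it equals $F_b$.

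Thus $F_b$ contains the equivalence class of $b$, and this class contains a dense open subset of $F_b$. It follows that $b$ and $b'$ are equivalent iff $F_b=F_{b'}$.

Set $e:=\max_b\dim F_b$, so $e\geq1$. Choose $N$ such that $\dim E_N(b)=e$ for some $b$. The variety of chains of $N$ links is smooth over $B^0$ via the initial point, and $\dim E_N(b)$ is the maximal rank of the endpoint map on the fiber over $b$. Hence $\dim E_N(b)=e$ on a dense open set, and there $F_b$ is the closure of $E_N(b)$. Over a smaller open set $B^1$, the closures of the $E_N(b)$ in $B$ form a flat family of reduced subschemes. Let $r$ be the resulting map to the Hilbert scheme and $B'$ the closure of its image. The fibers of $r$ are the intersections of $B^1$ with equivalence classes, and they have dimension $e$.\qed

\begin{say}[Proof of Theorem \ref{glue.thm}]
Let $U^0$ be as in Definition \ref{gluing.defn}. We may assume that $q$ is smooth on $U^0$; then $q(U^0)$ is a smooth open subset of $B$. Let $(Y,s,\pi)$ be a dominant cylinder.

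{\it Step 1. Pushing the cylinder into $U$.} Choose a dense, Zariski open subset $V\subset Y_0$ such that
\begin{itemize}
\item $q\circ\pi$ is a morphism near $V$,
\item $\psi$ is smooth on $V$ and $\psi(V)\subset q(U^0)$, and
\item $V$ is disjoint from the closure of $\pi^{-1}(X\setminus U^0)\setminus Y_0$.
\end{itemize}
The last condition can be met since $\pi$ is dominant.

By \cite{Siu76}, $Y_0$ has a Stein neighborhood in $Y$. On it there is a holomorphic vector field that lifts $\partial/\partial s$. Follow its flow from $Y_0$ for time $s$, apply $\pi$ and call the resulting map $\Psi_s$. We obtain the following.
\begin{enumerate}
\item If $\Lambda\subset Y_0$ is compact, then $\Psi_s:\Lambda\to U$ is defined and holomorphic for $0<|s|\ll1$.
\item If $\Lambda\subset V$ is compact, then $\Psi_s(\Lambda)\subset U^0$ for $0<|s|\ll1$, and $q\circ\Psi_s\to\psi$ uniformly on $\Lambda$ as $s\to0$.
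\end{enumerate}

Let $r:B^1\to B'$ be given by Lemma \ref{quot.lem} and set $U^1:=U^0\cap q^{-1}(B^1)$. Let $f$ be a broken map on $R$ that satisfies (\ref{gluing.defn}.1--2) for $r\circ q$ and $U^1$. Fix $\eta$ and $p$. Using the changes allowed by Paragraph \ref{change.say}, we turn $f$ into a broken map that satisfies (\ref{gluing.defn}.1--2) for $q$ and $U^0$. This will prove the theorem.

{\it Step 2. Reduction to one link for each cut.} Call a cut $\gamma_j$ {\it linked} if both adjacent pieces map it to $U^0$, and there are holomorphic maps $(\mu,t)$ and $(\mu,t')$ from $\gamma_j$ to $V\subset M\times\CC^*$ such that
$$
q\circ f_j=\psi(\mu,t)\quad\mbox{and}\quad q\circ f_{j+1}=\psi(\mu,t')\quad\mbox{near }\gamma_j.
$$
We show that all cuts may be assumed linked.

Let $\mathcal C_N$ be the variety of all tuples consisting of points $u_0,\dots,u_N\in U^0$ and of links from $q(u_{l-1})$ to $q(u_l)$ for $1\leq l\leq N$. Map it to $U^0\times U^0$ by $(u_0,u_N)$. Let $Z\subset U^1\times U^1$ be the Zariski closure of the image under $(f_j,f_{j+1})$ of a small, connected neighborhood of $\gamma_j$. Then $Z$ is irreducible and its two maps to $B'$ agree. So $Z$ is covered by the images of the $\mathcal C_N$.

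These images are constructible and countable in number, hence one of them contains a dense open subset of $Z$. Therefore some locally closed subvariety of some $\mathcal C_N$ is finite, \'etale and surjective over a dense open subset $Z^0\subset Z$. Only isolated points near $\gamma_j$ are mapped outside $Z^0$. After moving the cut, $(f_j,f_{j+1})$ maps a simply connected neighborhood of $\gamma_j$ to $Z^0$, and so it lifts to $\mathcal C_N$. Replace $\gamma_j$ by $N$ nearby parallel cuts and use the components $u_1,\dots,u_{N-1}$ of the lift as the new pieces. The new cuts are linked.

{\it Step 3. Inserting bands.} Enlarge $R$ slightly in all directions, to $R^+=[a^+,b^+]\times I^+$. For a small $\delta>0$ and each cut $\gamma_j$ set
\begin{gather*}
Q_j:=[x_j-2\delta,x_j+2\delta]\times I^+,\\
Q_j^-:=[x_j-2\delta,x_j-\delta]\times I^+,\qquad Q_j^+:=[x_j+\delta,x_j+2\delta]\times I^+.
\end{gather*}
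We may assume that $2\delta<\eta/2$, the bands $Q_j$ are disjoint and contain no zeros of $p$, and the conditions for a linked cut hold on all of $Q_j$. The bands, together with the components of $R^+\setminus\bigcup_j\{|\operatorname{Re}z-x_j|<\delta\}$, form a sequence of rectangles as in Lemma \ref{match.lem}. The overlaps are the $Q_j^\pm$. On the rectangles that are not bands, choose local sprays $F_j$ around the $f_j$ that map the overlaps into $U^0$.

On a band $Q_j$ write $t=e^\theta$ and $t'=e^{\theta'}$. By Runge's theorem there are polynomials $\tau_\nu$ that converge uniformly to $\theta$ on $Q_j^-$ and to $\theta'$ on $Q_j^+$. Let $\mu(z,w')$ be a local spray around $\mu:Q_j\to M$. For $w=(w',w'')$ in a small ball $\BB\subset\CC^{\dim M}\times\CC$, independent of $\nu$, set
$$
G_{j,\nu}(z,w):=\Psi_{s_\nu}\bigl(\mu(z,w'),\,e^{\tau_\nu(z)+w''}\bigr).
$$
Here the $s_\nu\neq0$ tend to $0$ and are chosen after $\tau_\nu$. By (1), we can take them so small that $G_{j,\nu}$ is a holomorphic map $Q_j\times\BB\to U$.

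If $\BB$ is small enough and $\nu\gg1$, then over $Q_j^\pm\times\BB$ the argument of $\Psi_{s_\nu}$ stays in a fixed compact subset of $V$. By (2), $G_{j,\nu}$ maps these sets to $U^0$, and $q\circ G_{j,\nu}$ converges uniformly to
$$
\psi\bigl(\mu(z,w'),t(z)e^{w''}\bigr)\mbox{ on }Q_j^-\times\BB,\qquad
\psi\bigl(\mu(z,w'),t'(z)e^{w''}\bigr)\mbox{ on }Q_j^+\times\BB.
$$
At $w=0$ these limits equal $q\circ f_j$ and $q\circ f_{j+1}$. Their $w$-derivatives are surjective since $\psi$ is smooth on $V$. The same holds for the $q\circ F_j$ on the overlaps, since $q$ is smooth on $U^0$.

{\it Step 4. Matching in $B$.} Apply Lemma \ref{match.lem}, with target $q(U^0)$, to the restrictions of the $q\circ F_j$ and the $q\circ G_{j,\nu}$ to the overlaps. For $\nu\gg1$ we get small functions $u_{j,\nu}$ and $v_{j,\nu}$, divisible by $p$, such that consecutive maps among the
$$
F_j\bigl(z,u_{j,\nu}(z)\bigr)\quad\mbox{and}\quad G_{j,\nu}\bigl(z,v_{j,\nu}(z)\bigr)
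$$
have the same composite with $q$ on their common overlap. Both map this overlap into $U^0$. Cut along the vertical midlines of the overlaps and restrict to $R$. We get a broken map that satisfies (\ref{gluing.defn}.1--2) for $q$. Since $u_{j,\nu}\to0$, it also satisfies (\ref{change.say}.1--3) for $\nu\gg1$.\qed
\end{say}

\section{Construction of cylinders}

A {\it stratum} of a pair $(X,D)$ is either $X$ or an irreducible component of an intersection of components of $D$. For a stratum $W$, let $D_W$ be the restriction to $W$ of the sum of those components of $D$ that do not contain $W$, and set $W^0:=W\setminus D_W$. Then $K_W+D_W=(K_X+D)|_W$ by adjunction.

Given $q:X\map B$, let $\Ind(q)$ be its indeterminacy locus. For $b\in B$, let $F_b\subset X$ be the fiber over $b$ of the closure of the graph of $q$. Set $e:=\dim X-\dim B$.

We first move the fibers into good position by a crepant modification. This is the usual argument for tropical compactifications \cite{Tev07}; see also \cite{AK00}.

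\begin{lem}\label{toroidal.lem}
There is a pair $(X',D')$ and a birational morphism $g:X'\to X$, inducing an isomorphism of the interiors, such that
\begin{enumerate}
\item $K_{X'}+D'=g^*(K_X+D)$, and
\item for $b$ in a dense open subset of $B$, the fiber $F'_b\subset X'$ of $q\circ g$ meets every stratum of codimension $k$ in dimension $\leq e-k$.
\end{enumerate}
\end{lem}

Proof. Take a resolution $\tilde X$ of the graph of $q$ on which the preimage $\tilde D$ of $D$ has simple normal crossings. Over a dense open subset of $B$, all strata of $(\tilde X,\tilde D)$ are smooth over $B$. The morphism $\tilde X\to X$ induces a map $\lambda:\tilde\Sigma\to\Sigma$ of cone complexes, which is linear and integral on each cone. By \cite{KKMS} there is a regular, projective subdivision $\Sigma'$ of $\Sigma$ such that the image of every cone of $\tilde\Sigma$ is a union of cones of $\Sigma'$. It defines a toroidal modification $(X',D')$, and (1) holds.

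The cones $\tau=\tau_0\cap\lambda^{-1}(\sigma)$, for $\tau_0\in\tilde\Sigma$ and $\sigma\in\Sigma'$, define a toroidal modification $\tilde X'\to\tilde X$ that maps to $X'$. The set $\lambda(\tau)=\lambda(\tau_0)\cap\sigma$ is a convex union of faces of $\sigma$. Hence it is a cone of $\Sigma'$, of dimension $\leq\dim\tau$. Thus the preimage of a codimension $k$ stratum of $X'$ is a union of open strata of $\tilde X'$ of codimension $\geq k$. These are torus bundles over open strata of $\tilde X$, so their fibers over $b$ have dimension $\leq e-k$. Since $\tilde X'$ surjects onto the graph of $q\circ g$, we get (2).\qed

\begin{say}[Generic points]\label{generic.say}
The assumptions of Theorem \ref{cyl.thm} pass to $(X',D')$, and a cylinder for $q\circ g$ gives one for $q$. So assume from now on that $X'=X$. Set $Z:=D\cup\Ind(q)$. There is a dense open subset $B^0\subset B$ such that, for $b\in B^0$, (\ref{toroidal.lem}.2) holds, $F_b$ has pure dimension $e$ and $\dim(F_b\cap Z)<e$.

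Let $k_0\subset\CC$ be a countable, algebraically closed field over which all these data are defined. Call $b\in B(\CC)$ {\it generic} if it lies on no proper closed subset defined over $k_0$. Generic points are in $B^0$. If an irreducible curve in $B$ contains a generic point, then all but countably many of its points are generic.

It is enough to find a cylinder such that the closure of the image of $\psi$ contains a generic point. Indeed, such a cylinder descends to a finitely generated, smooth $k_0$-subalgebra $A\subset\CC$, in such a way that $Y_A\to\Aff^1_A$ is smooth with zero fiber $M_A\times{\mathbb G}_m$ and (\ref{cyl.defn}.2) still holds. View $Y_A$ and $M_A$ as varieties over $k_0$ and extend scalars to $\CC$. This gives a new cylinder. The closure of its image in $B$ is defined over $k_0$ and contains a generic point, so it equals $B$.
\end{say}

There are two cases, depending on whether the generic fibers meet $\Ind(q)$. The assumptions of Theorem \ref{cyl.thm} are used only in the first.

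\begin{prop}\label{bb.prop}
Assume that $X$ is rationally connected, $-(K_X+D)$ is nef and $F_b\cap\Ind(q)=\emptyset$ for every generic $b$. Then there is a stratum $W$ and a morphism $h:\CC^*\to W^0$, with image not contained in $\Ind(q)$, such that the closure of the image of $q\circ h$ is a curve through a generic point.
\end{prop}

Proof. Call an irreducible rational curve {\it horizontal} if, for some generic $b$, it meets $F_b$ but is not contained in it. Such curves exist since any two points of $X$ lie on a rational curve. Let $C$ be a horizontal curve of minimal degree with respect to a fixed ample divisor, and let $W$ be the smallest stratum containing $C$. The image of $C$ in $B$ is a curve through a generic point. So we can choose a smooth point $x\in C$ in $W^0\setminus\Ind(q)$ such that $b:=q(x)$ is generic.

Let $\mathcal K$ be an irreducible component, containing $[C]$, of the normalized space of rational curves in $W$ with a marked point mapping to $x$; see \cite[Sec.~II.2]{Kol96}. It carries a $\PP^1$-bundle that maps to $W$, with a section that is contracted to $x$. Each curve of $W$ corresponds to at most finitely many points of $\mathcal K$. Set $d:=(D_W\cdot C)$. Since $-(K_W+D_W)$ is nef, the dimension estimate of \cite[Sec.~II.1]{Kol96} gives
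$$
\dim\mathcal K\geq-(K_W\cdot C)-2\geq d-2.
\eqno{(\ref{bb.prop}.1)}
$$

We claim that $\mathcal K$ is proper. Let $H$ be the class of the mobile linear system on $X$ given by $q$ and a projective embedding of $B$. Then $(H\cdot C)>0$, while every curve in $F_b$ has $H$-degree $0$. A member of $\mathcal K$, or a limit of such, is a connected cycle of rational curves through $x$ with positive $H$-degree. So it is not contained in $F_b$, and one of its components is horizontal. By the minimality of the degree, the cycle is irreducible and reduced. Thus $\mathcal K$ is proper by \cite[II.2.14]{Kol96}, and all its members are horizontal.

No member is contained in $D_W$, since $x\in W^0$. We are done if, for some member $\PP^1\to W$, the preimage of $D_W$ consists of at most $2$ points. Assume that it always has at least $3$ points; in particular $d\geq3$.

Locally on $\mathcal K$, choose a fiber coordinate $z$ such that the marked point is $z=\infty$. After a translation, the pull-back of $D_W$ has the equation
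$$
z^d+a_2z^{d-2}+\cdots+a_d=0,
$$
where the $a_i$ are regular functions without common zeros. This normalization determines $z$ up to scaling, so we get a morphism to a weighted projective space
$$
a:\mathcal K\to\PP(2,3,\dots,d).
$$

Suppose that $a$ contracts a complete curve $\Gamma$. Along $\Gamma$ the number of distinct roots is constant. After normalizing and a finite base change, the roots and the marked point form pairwise disjoint sections. Hence the bundle is $\Gamma\times\PP^1$, with $\Gamma\times\{\infty\}$ contracted to $x$. By the rigidity lemma, its map to $W$ factors through $\PP^1$. So all points of $\Gamma$ give the same curve, which is impossible.

Thus $a$ is finite, hence surjective by (\ref{bb.prop}.1). But then some member corresponds to $(z-1)^{d-1}(z+d-1)$, which has only $2$ roots. This is a contradiction.\qed

\medskip

In the second case the curves are found infinitely near to a point of indeterminacy.

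\begin{prop}\label{indet.prop}
Assume that there is a point $x\in F_b\cap\Ind(q)$ for some generic $b$. Then there is a cylinder such that the closure of the image of $\psi$ contains a generic point.
\end{prop}

Proof. By Zariski's main theorem, the fiber of the graph of $q$ over $x$ is connected and positive dimensional. It thus contains a curve through $b$, hence a generic point $b'\neq b$. So $x\in F_b\cap F_{b'}$.

Let $n=\dim X$. Choose an affine neighborhood $X^0$ of $x$ and \'etale coordinates
$$
(t,w)=(t_1,\dots,t_k,w_1,\dots,w_{n-k}):X^0\to\Aff^n,
$$
vanishing at $x$, such that $D\cap X^0=(t_1\cdots t_k=0)$. We allow $k=0$. We may write $q=(q_0:\cdots:q_N)$, where the $q_i$ are regular on $X^0$ with common zero set $\Ind(q)\cap X^0$.

{\it Step 1. Two arcs.} We claim that there are holomorphic germs $\alpha,\alpha':(\CC,0)\to(X^0,x)$, a vector $c\in(\CC^*)^k$ and $m\geq1$ such that, for $s\neq0$,
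$$
\alpha(s)\in F_b\setminus Z,\qquad\alpha'(s)\in F_{b'}\setminus Z,\qquad t(\alpha(s))=t(\alpha'(s))=cs^m.
$$
This is clear if $k=0$. If $k\geq1$, take $c$ general. The set $F_b\cap t^{-1}(\CC c)$ has dimension $\geq e-k+1$ at $x$. Its intersection with $(t=0)$ has dimension $\leq e-k$ by (\ref{toroidal.lem}.2). The rest of its intersection with $Z$ is the fiber over $[c]$ of
$$
(F_b\cap Z\cap X^0)\setminus(t=0)\to\PP^{k-1},
$$
so it also has dimension $\leq e-k$. Hence $F_b\cap t^{-1}(\CC c)$ contains a curve germ through $x$ that does not lie in $Z$. The same applies to $b'$. Suitable parametrizations of these two germs, composed with power maps, give $\alpha$ and $\alpha'$.

The lowest order coefficient of the vector $(q_i(\alpha(s)))_i$ represents $b\in\PP^N$, and that of $(q_i(\alpha'(s)))_i$ represents $b'$. We now write the arcs in the coordinates $(t,w)$ and replace them by Taylor polynomials of high order. This changes neither these coefficients nor the $t$-components.

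{\it Step 2. Interpolating between the arcs.} Set
$$
a(s,\tau):=(1-\tau)\alpha(s)+\tau\alpha'(s)\in\Aff^n.
$$
Its $t$-component is $cs^m$ and $a(0,\tau)=0$. Substituting $a$ into the power series of the $q_i$, we get a vector $Q(s,\tau)\in\CC[\tau][[s]]^{N+1}$. For $\tau_0\in\{0,1\}$ and rational $\kappa\geq0$, let $\rho_{\tau_0,\kappa}(\sigma)\in\CC[\sigma]^{N+1}$ be the coefficient of the lowest power of $s$ in $Q(s,\tau_0+s^\kappa\sigma)$. It defines a map $[\rho_{\tau_0,\kappa}]:\PP^1\to\PP^N$. We claim that one of these maps is not constant and has $b$ or $b'$ in its image.

To see this, write $Q(s,\tau_0+\tau)=\sum_jQ_j(s)\tau^j$. Let $o_j$ be the order of $Q_j$ and $\bar Q_j$ its lowest coefficient. Then $o_j\to\infty$, and $\rho_{\tau_0,\kappa}$ is the sum of the $\bar Q_j\sigma^j$ over those $j$ that minimize $o_j+\kappa j$. As $\kappa$ decreases from $\infty$ to $0$, these sets of indices run through finitely many consecutive vertices and edges of a Newton polygon, starting at $j=0$. So either all the $[\rho_{\tau_0,\kappa}]$ are constant with value $[\bar Q_0]$, or the first nonconstant one takes the value $[\bar Q_0]$ at $\sigma=0$.

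Here $[\bar Q_0]=b$ if $\tau_0=0$ and $[\bar Q_0]=b'$ if $\tau_0=1$. Since $\rho_{1,0}(\sigma)=\rho_{0,0}(\sigma+1)$ and $b\neq b'$, the first alternative cannot hold for both values of $\tau_0$. This proves the claim.

Fix such a $\rho=\rho_{\tau_0,\kappa}$. After replacing $s$ by a power, $\kappa$ is an integer and
$$
Q(s,\tau_0+s^\kappa\sigma)=s^\nu\bigl(\rho(\sigma)+O(s)\bigr)\quad\mbox{for some }\nu.
$$

{\it Step 3. The cylinder.} Choose $l>\max\{m,\nu\}$ and consider
$$
\Aff^1\times\CC^*\times\Aff^n\to\Aff^n,\qquad(s,\sigma,y)\mapsto a(s,\tau_0+s^\kappa\sigma)+s^ly.
$$
Its fiber product with $X^0\to\Aff^n$ is \'etale over $\Aff^1\times\CC^*\times\Aff^n$. Over $s=0$ it consists of copies of $\CC^*\times\Aff^n$, one for each preimage of $0$ in $X^0$. Remove all of them except the copy $Y_0$ belonging to $x$. Also remove the hypersurfaces $c_i+s^{l-m}y_i=0$ for $i\leq k$, which are disjoint from $Y_0$. Let $Y$ be the connected component containing $Y_0$, and let $\pi:Y\to X^0$ be the projection.

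Then $\pi$ is smooth where $s\neq0$, hence dominant. We have $\pi^{-1}(D)\subset Y_0$ since $t_i\circ\pi=s^m(c_i+s^{l-m}y_i)$. Finally, $l>\nu$ implies that $\psi(\sigma,y)=[\rho(\sigma)]$.\qed

\begin{say}[Proof of Theorem \ref{cyl.thm}]
By Paragraph \ref{generic.say} and Proposition \ref{indet.prop}, we may assume that Proposition \ref{bb.prop} applies. It remains to turn $h:\CC^*\to W^0$ into a cylinder.

Let $D_1,\dots,D_k$ be the components of $D$ that contain $W$, with defining sections $\sigma_i$ of $\mathcal O_X(D_i)$. Let $X^0$ be the complement of the other components. Set
$$
Y':=\bigl\{(x,v_1,\dots,v_k,s):\ x\in X^0,\ 0\neq v_i\in\mathcal O_X(D_i)|_x,\ s\in\Aff^1,\ \sigma_i(x)=sv_i\bigr\}.
$$
This variety is irreducible, smooth over the $s$-line, and dominates $X$. The preimage of $D$ lies in $Y'_0$, which is a torus bundle over $X^0\cap D_1\cap\cdots\cap D_k$. Since line bundles on $\CC^*$ are trivial, $h$ lifts to $Y'_0$. Let $\Gamma\subset Y'_0\times\CC^*$ be the graph of a lift.

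Blow up $\Gamma$ in $Y'\times\CC^*$ and remove the birational transform of $Y'_0\times\CC^*$. The resulting variety $Y$ is smooth over the $s$-line. Its fiber $Y_0$ is a torsor under a vector bundle on $\Gamma\cong\CC^*$, hence $Y_0\cong\Aff^n\times\CC^*$. The projection $\pi:Y\to X$ restricts to $(y,\sigma)\mapsto h(\sigma)$ on $Y_0$. So $Y$ is a cylinder with $\psi(y,\sigma)=q(h(\sigma))$, and Paragraph \ref{generic.say} completes the proof.\qed
\end{say}

\section{Examples}\label{sec.examples}

\begin{exmp}
Let $X\subset\PP^N$ be a smooth, positive dimensional complete intersection of degrees $d_1,\dots,d_c$ whose intersection with the hyperplane at infinity is a reduced, simple normal crossing divisor. If $\sum d_i\leq N$, then Corollary \ref{main.cor} applies to $X\cap\Aff^N$.

For instance, for $N\geq2$ there are entire functions $f_1,\dots,f_N$ with
$$
f_1^N+\cdots+f_N^N=1
$$
such that $(f_1,\dots,f_N)$ has dense image in the affine Fermat hypersurface. In particular, the $f_i$ satisfy no other independent polynomial relation.
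\end{exmp}

\begin{exmp}
The degree bound $n+1$ in Corollary \ref{main.cor} is sharp. By Borel's theorem, every entire curve in the complement of $n+2$ hyperplanes in general position in $\PP^n$ lies in a hyperplane.
\end{exmp}

\begin{exmp}
One cannot replace nef by big in Theorem \ref{main.thm}. Let $X$ be the Hirzebruch surface with a section $\Sigma$ of self-intersection $-m\leq-2$ and fiber class $F$. Let $D$ be the union of $\Sigma$ and three fibers. Then
$$
-(K_X+D)\sim\Sigma+(m-1)F
$$
is big, and $\Sigma$ is the only curve on which it is negative. However, $U$ maps onto the complement of three points in $\PP^1$, so every entire curve lies in a fiber.
\end{exmp}

\begin{exmp}
Without rational connectedness, Theorem \ref{main.thm} would include all projective Calabi--Yau manifolds, with $D=0$. These are not uniruled, so Proposition \ref{bb.prop} has no curves to start from, and we make no claim about them. For an arbitrary pair with $-(K_X+D)$ nef, the theorem does apply to the general fiber $F$ of the maximal rationally connected fibration, with boundary $D|_F$. Thus the Kobayashi pseudodistance of $U$ vanishes along these fibers.
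\end{exmp}

\end{document}
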